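\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{rk}[thm]{Remark}
\newtheorem*{thm*}{Theorem}
\newcommand\FK{\operatorname{FK}}
\newcommand\HH{\operatorname{HH}}
\newcommand\Ho{\operatorname{H}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\GL{\operatorname{GL}}
\newcommand\Gr{\operatorname{Gr}}
\newcommand\gr{\operatorname{gr}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\CC{\mathbb{C}}
\newcommand\cC{\mathcal{C}}
\newcommand\cH{\mathcal{H}}
\newcommand\cO{\mathcal{O}}
\newcommand\cT{\mathcal{T}}
\newcommand\cW{\mathcal{W}}
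\newcommand\cY{\mathcal{Y}}

\title{Finite generation of the Hochschild cohomology of the finite-dimensional Fomin--Kirillov algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Hochschild cohomology algebras of the Fomin--Kirillov algebras $\FK(3)$, $\FK(4)$ and $\FK(5)$ are finitely generated over every commutative Noetherian ring, and in particular in every characteristic. Over a field their Krull dimensions are $2$, $4$ and $8$. We also describe the linear structure of the Yoneda algebras, and we deduce the Etingof--Ostrik conjecture for the associated pointed Hopf algebras over the symmetric groups.
\end{abstract}

\section{Introduction}

The \textbf{Fomin--Kirillov algebras} $\FK(d)$ are quadratic algebras that arose in Schubert calculus \cite{FK}. In characteristic zero, $\FK(3)$, $\FK(4)$ and $\FK(5)$ are Nichols algebras of dimensions $12$, $576$ and $8294400$ (see \cite{FK,MS,GG}), whereas $\FK(d)$ was recently shown to be infinite-dimensional for $d\geqslant6$ \cite{AAH,Zh}. The three finite-dimensional cases are basic tests for the conjecture of P.~Etingof and V.~Ostrik \cite{EO} on the finite generation of the cohomology of finite-dimensional Hopf algebras.

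The Yoneda algebra of $\FK(3)$ is due to D.~\c{S}tefan and C.~Vay \cite{SV}. Over a field of characteristic other than $2$ and $3$, E.~Herscovich and Z.~Li presented $\HH^\bullet(\FK(3))$ by $14$ generators and $63$ relations \cite{HL1}, and then found its Gerstenhaber bracket \cite{HL2}. They also constructed a projective resolution of the trivial $\FK(4)$-module \cite{HL3}. In characteristic zero, K.~Chang \cite{Ch} identified the Ext groups of a twist of $\FK(4)$ with the homology of certain spaces of quasimaps, and did the same for $\FK(5)$ assuming a conjecture on an Igusa zeta function. He left the ring structure open. As far as we know, finite generation was not known for the Yoneda algebra or the Hochschild cohomology of $\FK(4)$ or $\FK(5)$.

We extend the finite generation theorem of \cite{HL1} to all the finite-dimensional cases, and we remove its hypothesis on the ground ring.

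\begin{thm*}[see Theorem \ref{thm:main}]
Let $\Bbbk$ be a commutative Noetherian ring and $A=\FK(d)$ with $d\in\{3,4,5\}$. Then $\HH^\bullet(A)$ is a finitely generated $\Bbbk$-algebra, and $\HH^\bullet(A,M)$ is a finitely generated module over it for every finitely generated bimodule $M$. If $\Bbbk$ is a field, the Krull dimension of $\HH^\bullet(A)$ is $2$, $4$ or $8$, respectively.
\end{thm*}

We do not obtain presentations by generators and relations, so in the case treated in \cite{HL1} the result of that article remains the more precise one.

The article is organized as follows. Section \ref{sec:gen} introduces the algebras and three prehomogeneous vector spaces. In Section \ref{sec:quasi} we recall the spaces of quasimaps of \cite{Ch} and stratify their central fibres, in the manner of \cite{GKM}. We bound the dimensions of the strata in Proposition \ref{prop:bound}, which replaces the conjecture assumed in \cite{Ch}. In Section \ref{sec:yoneda} we show that the homology of these spaces is the Yoneda algebra, over $\ZZ$ and as a ring. The filtration used there comes from \cite{ETW,KS}. In Section \ref{sec:struct} we compute leading terms of products and deduce that the Yoneda algebra is finitely generated. This step is modelled on the proof of finite generation for Coulomb branch algebras in \cite{BFN}. Section \ref{sec:HH} contains the proof of the main theorem and the application to Hopf algebras (see Corollary \ref{cor:EO}).

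\section{Generalities}\label{sec:gen}

We fix $d\in\{3,4,5\}$ and a commutative Noetherian ring $\Bbbk$, which acts centrally on all bimodules. Let $\Gamma=\mathbb{S}_d$, with neutral element $e$ and set of transpositions $\cT$, and let $N=d!$. For a real number $x$ we write $x^+=\max(x,0)$ and $x^-=\max(-x,0)$.

\subsection{The algebras}

The algebra $\FK(d)$ has generators $x_{ij}=-x_{ji}$, for $1\leqslant i\neq j\leqslant d$, and relations
\[x_{ij}^2=0,\qquad x_{ij}x_{kl}=x_{kl}x_{ij},\qquad x_{ij}x_{jk}+x_{jk}x_{ki}+x_{ki}x_{ij}=0\]
for distinct indices. Let $\FK'(d)$ be the algebra with generators $y_\tau$, for $\tau\in\cT$, and one relation $\sum y_\sigma y_\tau=0$ for each orbit of the permutation $(\sigma,\tau)\mapsto(\sigma\tau\sigma,\sigma)$ of $\cT^2$, the sum running over the orbit.

Both algebras are graded by length, called the \textbf{internal degree}, and by $\Gamma$, with $x_{ij}$ in degree $(ij)$ and $y_\tau$ in degree $\tau$. The group $\Gamma$ acts by $\gamma\cdot x_{ij}=x_{\gamma(i)\gamma(j)}$ and $\gamma\cdot y_\tau=\operatorname{sgn}(\gamma)y_{\gamma\tau\gamma^{-1}}$.

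\begin{fact}[\cite{Ve}]\label{fact:twist}
The algebra $\FK(d)$ is the twist of $\FK'(d)$ by a normalized $2$-cocycle $\Gamma\times\Gamma\to\{\pm1\}$.
\end{fact}

This holds over $\ZZ$. Indeed, in the Clifford algebra on orthonormal vectors $\xi_1,\dots,\xi_d$, the elements $[ij]=(\xi_i-\xi_j)/\sqrt2$ generate an extension of $\Gamma$ by $\{\pm1\}$. They satisfy $[ij][kl]=-[kl][ij]$ and $[ij][jk]=[jk][ki]=[ki][ij]$, so $x_{ij}\mapsto y_{(ij)}\otimes[ij]$ matches the two sets of relations.

From now on $A$ is either of these algebras, $A_+$ is its augmentation ideal and $R=\Ext^\bullet_A(\Bbbk,\Bbbk)$. We write $\Ext^{p,n}$ for the part of cohomological degree $p$ and internal degree $-n$, and $R_e$ for the part of $\Gamma$-degree $e$.

\subsection{Prehomogeneous vector spaces}

For $d=3,4,5$ respectively, let $V$ be the representation
\[\Sym^3\CC^2\otimes{\det}^{-1}\ \text{ of }\GL_2,\qquad \CC^2\otimes\Sym^2\CC^3\ \text{ of }\GL_2\times\GL_3,\qquad \CC^4\otimes\Lambda^2\CC^5\ \text{ of }\GL_4\times\GL_5.\]
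Let $G$ be the image of the group in $\GL(V)$ and $\mathfrak g$ its Lie algebra. The rank $r$ of $G$ is $2$, $4$ or $8$. We fix the diagonal torus, with cocharacter lattice $X_*$, and the usual positive roots. The letters $\alpha$ and $\chi$ denote roots of $G$ and weights of $V$. We set $\theta=\sum\chi$, $2\rho=\sum_{\alpha>0}\alpha$, $\cO=\CC[[t]]$ and $K=\CC((t))$.

The following facts belong to the parametrization of algebras of rank $d$ (see \cite{WY}, \cite[\S\S3--4]{LVW} and \cite[\S1]{Ch}).

\begin{fact}\label{fact:pv}
\begin{enumerate}
\item[(i)] We have $\dim G=\dim V$. There is an open orbit $U=Gv_0$, and the stabilizer of $v_0$ is $\Gamma$.
\item[(ii)] The discriminant $\Delta(v)$ is, up to a scalar, the determinant of the map $\mathfrak g\to V$, $\xi\mapsto\xi v$. Thus $U=\{\Delta\neq0\}$ and $\Delta(gv)=\theta(g)\Delta(v)$.
\item[(iii)] Pulling back the $\Gamma$-torsor $G\to U$ gives an equivalence from the groupoid of elements $v\in V(\cO)$ with $\operatorname{ord}_t\Delta(v)=1$, under the action of $G(\cO)$, to the groupoid of $\Gamma$-torsors over $K$ whose monodromy is a transposition.
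\end{enumerate}
\end{fact}

The hyperplanes $\alpha=0$ and $\chi=0$ divide the dominant chamber into finitely many relatively open rational cones, called \textbf{faces}. Let $V_{\delta\geqslant a}$ be the sum of the weight spaces with $\chi(\delta)\geqslant a$. A dominant $\delta$ is \textbf{admissible} if $V_{\delta\geqslant0}$ meets $U$. Let $\Lambda$ be the set of dominant elements of $\frac1NX_*$.

\begin{lem}\label{lem:adm}
The admissible elements form a union of closures of faces. The number of admissible $\delta\in\Lambda$ with $\theta(\delta)\leqslant n$ is finite, and it is $O(n^r)$.
\end{lem}

\begin{proof}
The space $V_{\delta\geqslant0}$ is constant on each face and can only grow on its boundary. It thus suffices to show that $\theta(\delta)>0$ for each admissible $\delta\in X_*\setminus\{0\}$. Take $y\in U\cap V_{\delta\geqslant0}$. Then $t^\delta y$ has a limit as $t\to0$, and $\Delta(t^\delta y)=t^{\theta(\delta)}\Delta(y)$, so $\theta(\delta)\geqslant0$. If $\theta(\delta)=0$, the limit is a point of $U$ fixed by $\delta$. This is impossible because $\Gamma$ is finite.
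\end{proof}

\section{The spaces of quasimaps}\label{sec:quasi}

\subsection{Definition and gluing}

Let $\cC$ be the projective $t$-line with an orbifold point of order $N$ at infinity. Its base point is the origin of the chart $w=t^{-1/N}$. Let $X_n$ parametrize the triples $(P,v,\iota)$, where $P$ is a $G$-bundle on $\cC$, $v$ is a section of $V_P=P\times^GV$, $\iota$ is a trivialization of $P$ at the base point that takes $v$ to $v_0$, and the divisor $D\subset\CC$ of $\Delta(v)$ has degree $n$. Let $\pi:X_n\to\Sym^n\CC$ send a triple to $D$, and let $F_n=\pi^{-1}(n\cdot0)$.

Away from $D$, the pair $(P,v)$ is the same thing as a $\Gamma$-covering, and $\iota$ is a point of one of its fibres. The monodromy of this covering at infinity is a locally constant function $X_n\to\Gamma$.

The next result is in \cite[\S1.1]{Ch} (see also \cite{CCK}). We recall the argument.

\begin{prop}\label{prop:X}
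The space $X_n$ is a smooth algebraic space of dimension $n$, and $\pi$ is proper.
\end{prop}

\begin{proof}
The pairs $(P,v)$ form an algebraic stack locally of finite type, and the choice of $\iota$ is a finite \'etale covering of an open substack. A triple has no nontrivial automorphisms, since $\cC\setminus D$ is connected. Deformations are governed by the complex $\mathfrak g_P\to V_P$. This map is injective and its cokernel is a torsion sheaf of length $n$, so $X_n$ is smooth of dimension $n$.

Every $G$-bundle on $\cC$ reduces to the maximal torus \cite{MT}. Hence $V_P$ is a sum of line bundles of degrees $\chi(\delta)$, for some $\delta\in\Lambda$ that determines $P$. The existence of $v$ forces $\delta$ to be admissible, and $\theta(\delta)=n$. By Lemma \ref{lem:adm}, $X_n$ is of finite type.

For the valuative criterion, suppose that $D$ is given over a discrete valuation ring and the triple over its fraction field. After a finite extension, the $\Gamma$-covering and $\iota$ extend uniquely over the complement of $D$, by Abhyankar's lemma and purity of the branch locus. Then $(P,v)$ is defined outside finitely many closed points of a regular surface. The bundle extends uniquely across them \cite[Thm. 6.13]{CS}, and so does the section.
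\end{proof}

By GAGA, the complex manifold $X_n$ also parametrizes holomorphic pairs $(P,v)$ on $\CC$ such that $\Delta(v)$ has $n$ zeros, together with a section of the $\Gamma$-covering over the region $\operatorname{Im}t\ll0$. Translations and positive dilations of $\CC$ act on $X_n$, and rotations act through rotations of $w$. For an open real interval $I$, let $X_n(I)$ be the open subset where all points of $D$ have real part in $I$.

\begin{lem}\label{lem:glue}
\begin{enumerate}
\item[(i)] If $I$ lies to the left of $J$, there is an isomorphism from $X_i(I)\times X_j(J)$ onto the open subset of $X_{i+j}$ where $D$ has degree $i$ over $I$ and degree $j$ over $J$. These \textbf{gluing maps} are associative and multiply the monodromies.
\item[(ii)] The fibre of $\pi$ over $\sum m_kx_k$, with the $x_k$ distinct, is homeomorphic to $\prod F_{m_k}$.
\item[(iii)] If $0\in I$, the inclusions $F_n\subset X_n(I)\subset X_n$ induce isomorphisms in homology.
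\end{enumerate}
\end{lem}

\begin{proof}
The given section trivializes the covering on any vertical strip or half-plane that misses $D$. We glue two triples along such a strip between their divisors. Cutting along the strip and extending trivially is the inverse operation. This proves (i), and (ii) follows after a rotation. For (iii), the dilations contract the base to $n\cdot0$, the map $\pi$ is proper, and $F_n$ is a neighbourhood retract.
\end{proof}

Gluing therefore makes $\bigoplus_n\Ho_\bullet(X_n;\ZZ)=\bigoplus_n\Ho_\bullet(F_n;\ZZ)$ an associative ring. For each abelian group $M$, the homology with coefficients in $M$ is a right module over it.

\subsection{Stratification of the central fibres}

Let $u=t^{1/N}$, $\tilde\cO=\CC[[u]]$, $\tilde K=\CC((u))$ and $\zeta=\exp(2\pi i/N)$. Take a point of $F=\bigsqcup_nF_n$ and trivialize $P$ on the formal disc at $0$. The datum $\iota$ trivializes the covering over the punctured $u$-line, so $v=gv_0$ for a definite $g\in G(\tilde K)$. Set
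\[\Gr_\gamma=G(\cO)\backslash\{g\in G(\tilde K)\mid g(\zeta u)=g(u)\gamma\}\qquad(\gamma\in\Gamma).\]
By Beauville--Laszlo gluing, $F$ is the closed subset of $\bigsqcup_\gamma\Gr_\gamma$ defined by $gv_0\in V(\cO)$. Fact \ref{fact:pv}(iii) says that the monodromy is a bijection $F_1\to\cT$.

For $\delta\in\frac1NX_*$ write $t^\delta=u^{N\delta}$ and $s_\delta=\exp(2\pi i\delta)$. Choose $\nu\in\frac1NX_*$ and $g_0\in G$ with $\gamma=g_0^{-1}s_\nu g_0$. Then $g\mapsto gg_0^{-1}t^{-\nu}$ identifies $\Gr_\gamma$ with the affine Grassmannian $G(\cO)\backslash G(K)$. The group $G(K)\cap t^\nu G(\tilde\cO)t^{-\nu}$ contains an Iwahori subgroup of the standard apartment. By the Bruhat decomposition, each point of $\Gr_\gamma$ thus has a representative $t^\delta h$ with $\delta\in\Lambda$ and $h\in G(\tilde\cO)$.

The element $\delta$, called the \textbf{type} of the point, is unique by the Cartan decomposition for $\tilde K$. Let $F^\delta$ be the set of points of $F$ of type $\delta$. For the dominance order, the union $F^{\leqslant\delta}$ of the $F^\varepsilon$ with $\varepsilon\leqslant\delta$ is closed. Define
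\[f(\delta)=\sum_{\alpha>0}\lfloor\alpha(\delta)\rfloor-\sum_\chi\lfloor\chi(\delta)^-\rfloor,\qquad
\cH_\delta=P_\delta^s\backslash\{h\in G\mid h^{-1}sh\in\Gamma,\ hv_0\in V_{\delta\geqslant0}\},\]
where $s=s_\delta$ and $P^s_\delta$ is the centralizer of $s$ in the parabolic subgroup with roots $\alpha(\delta)\geqslant0$. The variety $\cH_\delta$ is closed in a finite union of partial flag varieties, hence projective. It depends only on the face of $\delta$ and on the class of $\delta$ modulo $X_*$. It is empty unless $\delta$ is admissible, and it is nonempty for admissible $\delta\in X_*$.

\begin{prop}\label{prop:strata}
The stratum $F^\delta$ lies in $F_{\theta(\delta)}$. As a subscheme of the locus of type $\delta$, it is smooth of pure dimension $f(\delta)$. The morphism $p_\delta:F^\delta\to\cH_\delta$ given by $t^\delta h\mapsto h(0)$ is a homotopy equivalence.
\end{prop}

\begin{proof}
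The first assertion follows from Fact \ref{fact:pv}(ii). The locus of type $\delta$ is $I_\delta\backslash\mathcal K_\delta$, where
\[\mathcal K_\delta=\{h\in G(\tilde\cO)\mid h(\zeta u)\in s^{-1}h(u)\Gamma\},\qquad I_\delta=G(\tilde\cO)\cap t^{-\delta}G(\cO)t^\delta.\]
Since $G\to U$ is a $\Gamma$-torsor, $h\mapsto hv_0$ makes $\mathcal K_\delta$ a $\Gamma$-torsor over an open subset of the vector space $V(\tilde\cO)\cap t^{-\delta}V(K)$. The condition defining $F^\delta$ is that $hv_0$ lie in the subspace $V(\tilde\cO)\cap t^{-\delta}V(\cO)$. Counting exponents, this subspace has codimension $\sum_\chi\lfloor\chi(\delta)^-\rfloor$. Passing to jets of high order, we see that $F^\delta$ is cut out transversally. The same count for $\mathfrak g$ gives $\dim I_\delta\backslash\mathcal K_\delta=\sum_{\alpha>0}\lfloor\alpha(\delta)\rfloor$.

Finally, the substitutions $u\mapsto\lambda u$, for $\lambda\in[0,1]$, preserve $\mathcal K_\delta$, $I_\delta$ and the subspace above. They retract $F^\delta$ onto the set of classes of constant $h$, which is $\cH_\delta$.
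\end{proof}

\subsection{The dimensions of the strata}

\begin{prop}\label{prop:bound}
If $F^\delta\neq\emptyset$ and $f(\delta)\geqslant1$, then $\theta(\delta)-2f(\delta)\geqslant3$. Hence $F_n$ is finite for $n\leqslant4$, and $2\dim F_n\leqslant n-3$ for $n\geqslant3$.
\end{prop}

\begin{proof}
In this proof all roots and weights are evaluated at $\delta$. Put $L=2\rho-\sum_\chi\chi^-$. We first show that $f(\delta)\leqslant L$.

Since $\cH_\delta\neq\emptyset$, there is $y\in U\cap V_{\delta\geqslant0}$ fixed by $s_\delta$. The isomorphism $\xi\mapsto\xi y$ from $\mathfrak g$ to $V$ commutes with $s_\delta$ and maps $\mathfrak g_{\delta\geqslant a}$ into $V_{\delta\geqslant a}$ for every $a$. We can therefore list the weights $\alpha_k$ of $\mathfrak g$, zeros included, and the weights $\chi_k$ of $V$ so that each $\chi_k-\alpha_k$ is a nonnegative integer. Then $\lfloor\alpha_k^-\rfloor-\lfloor\chi_k^-\rfloor\leqslant\alpha_k^--\chi_k^-$, and summing over $k$ gives the claim.

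Suppose $d=3$ and $\delta=(a_1,a_2)$. The weights are $2a_1-a_2$, $a_1$, $a_2$ and $2a_2-a_1$. Admissibility gives $a_2\geqslant0$, so $L=\min(a_1-a_2,a_2)$. Thus $\theta=2(a_1-a_2)+4a_2\geqslant6L$, which suffices.

Suppose now $d=4$ or $5$, and write $\delta=(a_1,a_2,\dots;b_1,b_2,\dots)$. The weights are $[i;jk]=a_i+b_j+b_k$, with $j\leqslant k$ if $d=4$ and $j<k$ if $d=5$. The positive roots are $a_{ij}=a_i-a_j$ and $b_{ij}=b_i-b_j$ for $i<j$. Let $\alpha_a$ and $\alpha_b$ be the two highest roots. For $d=4$ set
\[E=\{[1;33],[2;33],[2;23],[2;22],[2;13]\},\qquad E_a=E\cup\{[2;12]\},\qquad E_b=E\cup\{[1;23]\}.\]
For $d=5$, let $E$ consist of $[1;45]$, of the $[i;jk]$ with $i\geqslant2$ and $jk\in\{45,35,34,25\}$, of the $[i;jk]$ with $i\geqslant3$ and $jk\in\{24,15\}$, and of $[4;23]$ and $[4;14]$. Set $E_a=E\cup\{[4;13]\}$ and $E_b=E\cup\{[1;35]\}$.

The linear form $\theta/2-2\rho$ has coefficients $(2,4;2,4,6)$ for $d=4$ and $(2,4,6,8;4,6,8,10,12)$ for $d=5$. The sum of the elements of $E$ has coefficients $(1,4;1,3,6)$ and $(1,4,6,8;3,6,7,10,12)$, respectively. Hence $\theta/2-2\rho=\alpha_*+\sum_{\chi\in E_*}\chi$ for $*\in\{a,b\}$, that is,
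\begin{equation}\label{eq:cert}
\frac\theta2-L=\alpha_*+\sum_{\chi\in E_*}\chi^++\sum_{\chi\notin E_*}\chi^-.
\end{equation}

Assume that $f(\delta)\geqslant1$ and $\theta-2f(\delta)\leqslant2$. The left side of \eqref{eq:cert} is then at most $1$, so all roots are at most $1$. As $f(\delta)\geqslant1$, one of $\alpha_a$ and $\alpha_b$ equals $1$. Moreover, if $\alpha_*=1$, then the weights in $E_*$ are nonpositive and the others are nonnegative. We shall assign to the roots of value $1$ distinct weights of value at most $-1$. This gives $f(\delta)\leqslant0$, a contradiction.

In each column of the following table, the root plus the weight assigned to it is a weight known to be nonpositive in that case.
\begin{center}
\small
\begin{tabular}{|c|c|c|c||c|c|c|c|}
\hline
$d=5$&only $\alpha_a=1$&only $\alpha_b=1$&both&$d=4$&only $\alpha_a=1$&only $\alpha_b=1$&both\\
\hline
$a_{12}$&$[2;45]$&&&$a_{12}$&$[2;33]$&&$[2;33]$\\
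$a_{13}$&$[3;45]$&&$[3;35]$&$b_{12}$&&$[2;23]$&$[2;22]$\\
$a_{14}$&$[4;45]$&&$[4;45]$&$b_{13}$&&$[2;33]$&$[2;23]$\\
$a_{23}$&$[3;34]$&&$[3;34]$&$b_{23}$&&$[1;33]$&$[1;33]$\\
$a_{24}$&$[4;25]$&&$[4;25]$&&&&\\
$a_{34}$&$[4;24]$&&$[4;24]$&&&&\\
$b_{12}$&&$[3;25]$&&&&&\\
$b_{13}$&&$[3;35]$&&&&&\\
$b_{14}$&&$[3;45]$&$[4;34]$&&&&\\
$b_{15}$&&$[4;45]$&$[4;35]$&&&&\\
$b_{23}$&&$[2;35]$&&&&&\\
$b_{24}$&&$[2;45]$&$[2;45]$&&&&\\
$b_{25}$&&$[4;35]$&$[3;45]$&&&&\\
$b_{34}$&&$[1;45]$&$[1;45]$&&&&\\
$b_{35}$&&$[4;25]$&$[4;15]$&&&&\\
$b_{45}$&&$[4;15]$&$[2;35]$&&&&\\
\hline
\end{tabular}
\end{center}
It remains to consider the four roots omitted when $d=5$ and $\alpha_a=\alpha_b=1$.

If $b_3>b_5$, then $b_{12}$, $b_{13}$ and $b_{23}$ are less than $1$. So is $a_{12}$, because $[2;15]\geqslant0\geqslant[4;13]$ gives $a_2>a_4$.

If $b_3=b_5$, use the kernel of $\GL_4\times\GL_5\to G$ to normalize $b_5=0$. From $[3;15]\leqslant0\leqslant[3;23]$ we get $b_2=b_1=1$. From $[1;35]=0$ and $[2;25]\leqslant0$ we then get $\delta=(0,-1,-1,-1;1,1,0,0,0)$. Here nine roots equal $1$ and nine weights equal $-1$, so $f(\delta)=0$.
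\end{proof}

\section{The Yoneda algebra as a homology ring}\label{sec:yoneda}

In this section $\Bbbk=\ZZ$. Let $X_n^p\subset X_n$ be the open subset where the points of $D$ have at least $p$ distinct real parts. Let $Y_n\subset X_n$ be the closed subset where $D$ lies on the imaginary axis. By Lemma \ref{lem:glue}, $X_n^p\setminus X_n^{p+1}$ is the disjoint union of the spaces
\[\{x_1<\dots<x_p\}\times Y_{n_1}\times\dots\times Y_{n_p},\]
taken over all decompositions $n=n_1+\dots+n_p$ into positive integers. Poincar\'e duality on $X_n^p$ gives
\begin{equation}\label{eq:PD}
\Ho_j(X_n^p,X_n^{p+1};M)\cong\bigoplus\Ho_c^{2n-p-j}(Y_{n_1}\times\dots\times Y_{n_p};M).
\end{equation}

\begin{lem}\label{lem:pure}
For $n\geqslant1$, the homology $\Ho_\bullet(X_n,X_n^2;\ZZ)$ is a free abelian group $C_n$ of finite rank, concentrated in degree $n-1$.
\end{lem}

\begin{proof}
Let $M$ be any abelian group. By Proposition \ref{prop:bound}, $2\dim F_m\leqslant m-1$ for $m\geqslant1$. By Lemma \ref{lem:glue}(ii), the part of $Y_n$ where $D$ has $k$ distinct points thus has real dimension at most $k+(n-k)=n$. So \eqref{eq:PD} with $p=1$ gives $\Ho_j(X_n,X_n^2;M)=0$ for $j<n-1$.

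By induction on $n$, \eqref{eq:PD} and the K\"unneth formula, $\Ho_\bullet(X_n^p,X_n^{p+1};M)$ is concentrated in degree $n-p$ for $p\geqslant2$. Hence $\Ho_j(X_n^2;M)=0$ for $j>n-2$. Also, $\Ho_j(X_n;M)=\Ho_j(F_n;M)=0$ for $j>n-1$. The long exact sequence gives $\Ho_j(X_n,X_n^2;M)=0$ for $j>n-1$, and shows that the integral groups are finitely generated. Freeness follows from the universal coefficient theorem.
\end{proof}

\begin{thm}\label{thm:yoneda}
The homogeneous components of $A$ are free over $\ZZ$. For every abelian group $M$, viewed as a trivial $A$-module, there are isomorphisms
\[\Ext_A^{p,n}(\ZZ,M)\cong\Ho_{n-p}(X_n;M).\]
They take the $\Gamma$-grading to the grading by monodromy. They take the Yoneda product to the gluing product, up to signs that depend only on the degrees of the factors.
\end{thm}

\begin{proof}
Put $\Omega_n^p=\Ho_{n-p}(X_n^p,X_n^{p+1};\ZZ)$ for $n\geqslant1$, and $\Omega_0=\ZZ$ in degree $p=0$. The connecting maps make $\Omega_n$ a complex. By Lemma \ref{lem:pure} and \eqref{eq:PD}, the spectral sequence of the filtration is concentrated on one line, so $\Ho^p(\Omega_n\otimes M)=\Ho_{n-p}(X_n;M)$.

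Real affine maps preserve the filtration, so the inclusion $X_n(I)\subset X_n$ induces an isomorphism on the homology of each of its terms. The gluing maps add the numbers of distinct real parts. They therefore make $\Omega=\bigoplus_n\Omega_n$ a differential graded ring, whose cohomology is the ring defined after Lemma \ref{lem:glue}. Under \eqref{eq:PD}, the product is the K\"unneth map followed by extension by zero from an open box in the cell $\{x_1<\dots<x_p\}$. Hence $\Omega$ is the tensor algebra on $C=\bigoplus_nC_n$.

Multiply the differential of $\Omega_n$ by $(-1)^n$, and the product on $\Omega^p_i\otimes\Omega^q_j$ by $(-1)^{pj}$. The sign in the Leibniz rule then becomes $(-1)^p$. So $\Omega$ is the cobar construction of the coassociative coproduct $C\to C\otimes C$ given by the differential. In other words, $\Omega$ is the normalized cochain algebra of the graded algebra $B=\ZZ\oplus\bigoplus_nC_n^*$. This proves the statement with $B$ in place of $A$.

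We now identify $B$. As $X_1=F_1\times\CC$, the group $B_1$ has a basis $\{y_\tau\}_{\tau\in\cT}$. Let $k$ be any field. By Proposition \ref{prop:bound},
\[\Ext^{1,n}_{B\otimes k}(k,k)=\Ho_{n-1}(F_n;k)=0\quad(n\geqslant2),\qquad \Ext^{2,n}_{B\otimes k}(k,k)=\Ho_{n-2}(F_n;k)=0\quad(n\geqslant3).\]
Thus $B\otimes k$ is quadratic. Its relations are dual to the surjection $\Ho_0(X_2^2)\to\Ho_0(X_2)$, where $\pi_0(X_2^2)=\cT^2$.

The space $X_2$ is smooth and finite over $\Sym^2\CC$, so removing the locus where $D$ is a double point does not change its set of components. What remains is a covering of the configuration space of two points, with fibre $\cT^2$ and the Hurwitz monodromy $(\sigma,\tau)\mapsto(\sigma\tau\sigma,\sigma)$. The quadratic relations of $B$ are therefore the orbit sums.

We obtain a morphism $\FK'(d)\to B$ that becomes an isomorphism over every field. Since $B$ is free of finite rank in each degree, it is an isomorphism over $\ZZ$. Finally, the twist of Fact \ref{fact:twist} changes the cochain complex by an isomorphism, and multiplies its product by values of the cocycle.
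\end{proof}

\section{Structure of the Yoneda algebra}\label{sec:struct}

\subsection{Linear structure}

Let $Z_\delta\subset F^{\leqslant\delta}\times\cH_\delta$ be the closure of the graph of $p_\delta$. It is projective of pure dimension $f(\delta)$. For $c\in\Ho^j(\cH_\delta;M)$, define
\[a_\delta(c)=\operatorname{pr}_{1*}\big(\operatorname{pr}_2^*c\cap[Z_\delta]\big)\in\Ho_{2f(\delta)-j}(F^{\leqslant\delta};M).\]
This use of graphs to split a filtration is borrowed from \cite{Ka}.

\begin{prop}\label{prop:linear}
The maps $a_\varepsilon$ identify $\Ho_\bullet(F^{\leqslant\delta};M)$ with $\bigoplus_{\varepsilon\leqslant\delta}\Ho^\bullet(\cH_\varepsilon;M)$. Moreover,
\[\Ext_A^{p,n}(\Bbbk,\Bbbk)\cong\bigoplus_{\delta\in\Lambda,\ \theta(\delta)=n}\Ho^{p-n+2f(\delta)}(\cH_\delta;\Bbbk).\]
\end{prop}

\begin{proof}
The restriction of $a_\delta(c)$ to the Borel--Moore homology of $F^\delta$ is $p_\delta^*c\cap[F^\delta]$. By Proposition \ref{prop:strata} and Poincar\'e duality, this defines an isomorphism from $\Ho^\bullet(\cH_\delta;M)$. Add the strata one at a time, in an order refining the dominance order. At each step, $a_\delta$ splits the long exact sequence of the pair. The last formula follows from Theorem \ref{thm:yoneda}.
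\end{proof}

The next result is needed only for Corollary \ref{cor:EO}.

\begin{prop}\label{prop:parity}
The group $\Ho^\bullet(\cH_\delta;\ZZ)$ is free and concentrated in even degrees. Hence $\Ext_A^{p,n}(\Bbbk,\Bbbk)$ is free of rank independent of $\Bbbk$, and it vanishes if $n-p$ is odd.
\end{prop}

\begin{proof}
We use the following result of \cite[\S3]{DLP}. For a nilpotent element in the Lie algebra of a connected reductive group, the fixed locus of the Jacobson--Morozov torus in the Springer fibre has torsion-free homology, concentrated in even degrees.

Recall that $(G,V)=(\hat G_0,\hat{\mathfrak g}_1)$ for a grading of the group $\hat G$ of type $G_2$, $F_4$ or $E_8$, and that twice this grading is the Jacobson--Morozov grading of $v_0$. The centralizer $\hat G^s$ of $s=s_\delta$ is connected, since $\hat G$ is simply connected. So is $G^s$, which is a Levi subgroup of it.

Choose a small $\varepsilon$ that is positive on the positive roots of $G$ and on the weights of $V$, with $\delta+\varepsilon$ regular for $\hat G$. It defines a Borel subalgebra $\mathfrak b$ of $\operatorname{Lie}\hat G^s$ with $\mathfrak b\cap V=V^s_{\delta\geqslant0}$, and a Borel subgroup $B^s\subset P^s_\delta$ of $G^s$. Define $\cH'_\delta$ as $\cH_\delta$, but with $B^s$ in place of $P_\delta^s$. The map $h\mapsto\operatorname{Ad}(h^{-1})\mathfrak b$ identifies the part of $\cH'_\delta$ where $h^{-1}sh=\gamma$ with a union of components of the above fixed locus, for $v_0$ and the group $\hat G^\gamma$.

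On that part, $\cH'_\delta\to\cH_\delta$ is a pullback of $B^s\backslash G^s\to P^s_\delta\backslash G^s$. By the Leray--Hirsch theorem, $\Ho^\bullet(\cH_\delta;\ZZ)$ is a direct summand of $\Ho^\bullet(\cH'_\delta;\ZZ)$.
\end{proof}

\subsection{Leading terms of products}

For admissible $\mu\in X_*$, let $z_\mu=a_\mu(1)$, the fundamental class of the closure of $F^\mu$. Since $s_\mu=1$, its monodromy is trivial, so $z_\mu\in R_e$. Its internal degree is thus even, and so is its cohomological degree $\theta(\mu)-2f(\mu)$. The latter is positive if $\mu\neq0$, by Proposition \ref{prop:bound}.

\begin{lem}\label{lem:lead}
Suppose that $F^\delta\neq\emptyset$ and that $\mu\in X_*$ lies in the closure of the face of $\delta$. Then $\mu$ is admissible and $\cH_{\delta+\mu}=\cH_\delta$. For $c\in\Ho^\bullet(\cH_\delta;M)$, the difference
\[a_\delta(c)\cdot z_\mu-a_{\delta+\mu}(c)\]
is a sum of classes $a_\varepsilon(c')$ with $\varepsilon<\delta+\mu$.
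\end{lem}

\begin{proof}
The first assertions follow from Lemma \ref{lem:adm} and the fact that $\delta+\mu$ lies in the face of $\delta$. For each weight, $\chi(\delta)\geqslant0$ implies $\chi(\mu)\geqslant0$, and $\chi(\delta)\leqslant0$ implies $\chi(\mu)\leqslant0$. Hence $f(\delta+\mu)=f(\delta)+f(\mu)$.

\emph{Step 1: a degeneration of the product.} Let $\cY$ be the scheme of triples $(x,z,P')$ of the following kind. Here $x\in\CC$, the point $z\in Z_\delta$ lies over some $(P,v,\iota)\in F$, and $P'$ is a modification of $P$ at $x$ of type at most $\mu$ such that $v$ is a regular section of $V_{P'}$. Type $\mu$ means that $v$ is replaced by $(t-x)^\mu v$ in suitable trivializations. The scheme $\cY$ is proper over $\CC$. It has morphisms
\[m:\cY\to X_{\theta(\delta+\mu)},\quad(x,z,P')\mapsto(P',v,\iota),\qquad\text{and}\qquad q:\cY\to Z_\delta\to\cH_\delta.\]
Let $\cY^\circ$ be the open subset where $z$ lies over $F^\delta$ and the modification has type exactly $\mu$. Let $\cW$ be the closure of $\cY^\circ\cap\{x\neq0\}$, with its reduced structure.

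Near any $x\neq0$ the pair $(P,v)$ is trivial. So over $\CC\setminus\{0\}$ the family $\cW$ is locally a product, with fibre $Z_\delta\times\overline{F^\mu}$, and at $x=1$ the map $m$ is the gluing map. The fibre cycles $[\cW_0]$ and $[\cW_1]$ are homologous in $\cW$, since both are the cap product of $[\cW]$ with the pullback of the generator of $\Ho^2_c(\CC)$. Therefore
\begin{equation}\label{eq:special}
a_\delta(c)\cdot z_\mu=m_*\big(q^*c\cap[\cW_0]\big).
\end{equation}

\emph{Step 2: the special fibre.} We use the standard properties of convolution in an affine Grassmannian (see \cite[\S4]{MV}). A composite of modifications of types at most $\lambda$ and at most $\lambda'$ has type at most $\lambda+\lambda'$. Over the orbit of type $\lambda+\lambda'$ the convolution morphism is an isomorphism, and there the two types are exactly $\lambda$ and $\lambda'$.

Apply this over $\tilde K$, with $\lambda=N\delta$ and $\lambda'=N\mu$. We get $m(\cY_0)\subset F^{\leqslant\delta+\mu}$. We also get that the open subscheme $\cY'$ of $\cY_0$ lying over $F^{\delta+\mu}$ is contained in $\cY^\circ$, and that $m:\cY'\to F^{\delta+\mu}$ is a proper monomorphism.

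This map is surjective. Indeed, let $t^{\delta+\mu}h\in F^{\delta+\mu}$ and $y=hv_0\in V(\tilde\cO)$. The components of $t^\delta y=t^{-\mu}(t^{\delta+\mu}y)$ lie in $K$. They are regular if $\chi(\delta)\geqslant0$, because $y$ is regular. They are regular if $\chi(\delta)<0$, because then $\chi(\mu)\leqslant0$. Thus $t^\delta h\in F^\delta$, and the given point is a modification of it of type $\mu$.

As $F^{\delta+\mu}$ is reduced, $m:\cY'\to F^{\delta+\mu}$ is an isomorphism. It identifies $q$ with $p_{\delta+\mu}$.

\emph{Step 3: the multiplicity.} Dropping the condition on $v$ embeds $\cY^\circ$ in a smooth scheme over $\CC$ of relative dimension $f(\delta)+2\rho(\mu)$. There $\cY^\circ$ is the zero scheme of a section of a vector bundle of rank $\sum_\chi\chi(\mu)^-$, namely of the class of $v$ in the quotient of the lattice $V_P$ at $x$ by $V_P\cap V_{P'}$.

By Step 2, along $\cY'$ its special fibre is smooth of the expected dimension $f(\delta)+f(\mu)$. So $\cY^\circ\to\CC$ is smooth along $\cY'$. Hence $\cY'\subset\cW$, and the components of $\cY'$ occur in $[\cW_0]$ with multiplicity one.

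The right side of \eqref{eq:special} is thus a class on $F^{\leqslant\delta+\mu}$ whose restriction to $F^{\delta+\mu}$ is $p_{\delta+\mu}^*c\cap[F^{\delta+\mu}]$. The class $a_{\delta+\mu}(c)$ has the same restriction, and we conclude by Proposition \ref{prop:linear}.
\end{proof}

For each admissible face $\sigma$, choose a finite set of nonzero generators of the monoid $\bar\sigma\cap X_*$, which exists by Gordan's lemma. Let $S\subset R_e$ be the $\Bbbk$-subalgebra generated by the finitely many corresponding classes $z_\mu$.

\begin{prop}\label{prop:fg}
For each finitely generated $\Bbbk$-module $M$ with trivial $A$-action, $\Ext^\bullet_A(\Bbbk,M)$ is a finitely generated right $S$-module.
\end{prop}

\begin{proof}
Since $A$ is defined and free over $\ZZ$, Theorem \ref{thm:yoneda} lets us work with $\bigoplus_n\Ho_\bullet(F_n;M)$. The signs in that theorem do not affect generation.

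For an admissible face $\sigma$, the set $\sigma\cap\frac1NX_*$ is stable under adding elements of $\bar\sigma\cap X_*$. By Gordan's and Dickson's lemmas, it is a finite union of translates of this monoid. Let $\Lambda_0$ be the finite set of the base points of these translates, for all $\sigma$. The sum of the images of the $a_\delta$ with $\delta\in\Lambda_0$ is a finitely generated $\Bbbk$-module. Let $Q$ be the $S$-submodule it generates.

We show that $Q$ contains every $a_\varepsilon(c)$, by induction on $\theta(\varepsilon)$ and then on the dominance order. We may assume $F^\varepsilon\neq\emptyset$ and $\varepsilon\notin\Lambda_0$. Then $\varepsilon=\delta+\mu$, where $\delta$ lies in the face of $\varepsilon$ and $\mu$ is one of the generators chosen for that face. Since $\theta(\delta)<\theta(\varepsilon)$, we have $a_\delta(c)\cdot z_\mu\in Q$. Lemma \ref{lem:lead} gives $a_\varepsilon(c)\in Q$. These classes span the whole module by Proposition \ref{prop:linear}.
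\end{proof}

\section{Algebraic structure of the Hochschild cohomology}\label{sec:HH}

We can now state our main result.

\begin{thm}\label{thm:main}
Let $\Bbbk$ be a commutative Noetherian ring, $d\in\{3,4,5\}$, and $A=\FK(d)$ or $\FK'(d)$.
\begin{enumerate}
\item[(i)] The $\Bbbk$-module $A$ is free of rank $12$, $576$ or $8294400$, respectively.
\item[(ii)] The $\Bbbk$-algebra $\HH^\bullet(A)$ is finitely generated. For each finitely generated $A$-bimodule $M$, the $\HH^\bullet(A)$-module $\HH^\bullet(A,M)$ is finitely generated.
\item[(iii)] If $\Bbbk$ is a field, $\HH^\bullet(A)$ has Krull dimension $r=2$, $4$ or $8$, respectively. For large $p$, the function $\dim\HH^p(A)$ is a quasi-polynomial in $p$ of degree $r-1$.
\end{enumerate}
\end{thm}

To transfer Proposition \ref{prop:fg} to Hochschild cohomology we need one more lemma. It is the usual construction for comodule algebras over a Hopf algebra.

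\begin{lem}\label{lem:lift}
There is a morphism of graded algebras $\varphi:R_e\to\HH^\bullet(A)$ whose composite with the canonical morphism $\HH^\bullet(A)\to R$ is the inclusion.
\end{lem}

\begin{proof}
The algebra $R_e$ is the Ext algebra of $\Bbbk$ in the category of $\Gamma$-graded left $A$-modules. Given such a module $M$, let $A$ act on the right of $M\otimes A$ by multiplication. Let a generator $x$ act on the left by
\[x(m\otimes a)=xm\otimes a+m\otimes(\gamma^{-1}\cdot x)a\qquad(m\in M_\gamma).\]
The cross terms in the action of a monomial $xx'$, with $x'$ of $\Gamma$-degree $\tau$, are given by the tensor $x\otimes x'+x'\otimes\tau\cdot x$. These tensors cancel in each defining relation, so $M\otimes A$ is a bimodule.

The functor $M\mapsto M\otimes A$ is exact and sends $\Bbbk$ to $A$, so it induces $\varphi$. Its composite with $-\otimes^{\mathbf L}_A\Bbbk$ is the functor that forgets the grading.
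\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:yoneda}, $A$ is obtained by base change from a free $\ZZ$-module. Its rank is the known dimension over $\QQ$. This proves (i).

The morphism $\varphi$ is injective, $\HH^\bullet(A)$ is graded commutative, and the $z_\mu$ have even degree. So $S\cong\varphi(S)$ is a finitely generated commutative $\Bbbk$-algebra, and it is Noetherian.

If $A_+$ acts by zero on both sides of $M$, then $\HH^\bullet(A,M)=\Ext^\bullet_A(\Bbbk,M)$, and $\HH^\bullet(A)$ acts through $R$. By Lemma \ref{lem:lift} and Proposition \ref{prop:fg}, this module is finitely generated over $\varphi(S)$. Since $A_+$ is nilpotent, every finitely generated bimodule has a finite filtration with quotients of this kind. The long exact sequences show that $\HH^\bullet(A,M)$ is always finitely generated over $\varphi(S)$. Taking $M=A$ completes the proof of (ii).

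Let $\Bbbk$ be a field. Only finitely many varieties $\cH_\delta$ occur. By Proposition \ref{prop:linear} and Lemma \ref{lem:adm}, the sum of the spaces $\Ext_A^{\bullet,m}(\Bbbk,\Bbbk)$ with $m\leqslant n$ has dimension $O(n^r)$. On the other hand, the dominant $\delta$ with all $\chi(\delta)>0$ form an admissible cone of dimension $r$, and $\cH_\delta\neq\emptyset$ at each of its integral points. So this dimension grows exactly like $n^r$.

As $R$ is a finite faithful $S$-module, $S$ has Krull dimension $r$. The same holds for $\HH^\bullet(A)$, which is finite over $\varphi(S)$. The generators of $S$ have positive cohomological degree, so the Hilbert--Serre theorem gives the last assertion.
\end{proof}

\begin{rk}
For $d=3$, the algebra $S$ may be generated by the $z_\mu$ with $\mu=(1,0)$, $(1,1)$ and $(2,1)$. Their bidegrees $(p,n)$ are $(2,2)$, $(4,4)$ and $(4,6)$, and the last is that of the generator $X_{14}$ of \cite{HL1}. For $d=4$, the cocharacters $(1,0;0,0,0)$, $(0,0;1,0,0)$ and $(0,-2;2,1,0)$ give classes of bidegrees $(4,6)$, $(4,8)$ and $(6,12)$, which are not nilpotent by Lemma \ref{lem:lead}. Classes in these bidegrees were predicted in \cite{Ch} from the denominator of the Igusa zeta function.
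\end{rk}

We end with the application to the conjecture of Etingof and Ostrik. The case of the bosonization $\FK(3)\#\Bbbk\mathbb S_3$ is in \cite{SV}.

\begin{cor}\label{cor:EO}
Let $\Bbbk$ be a field of characteristic zero and $d\in\{3,4,5\}$. Let $H$ be a Hopf algebra whose associated graded Hopf algebra for the coradical filtration is $\FK(d)\#\Bbbk\mathbb S_d$ or $\FK'(d)\#\Bbbk\mathbb S_d$. Then $\Ext^\bullet_H(\Bbbk,\Bbbk)$ is a finitely generated algebra, and $\Ext^\bullet_H(\Bbbk,M)$ is a finitely generated module over it for each finite-dimensional $H$-module $M$.
\end{cor}

\begin{proof}
The algebra $R_e$ is graded commutative, finite over $S$ and stable under $\Gamma$. By Noether's theorem, it is finite over the finitely generated algebra $R_e^\Gamma$, and hence so is $R$. It follows that $\Ext^\bullet_{\gr H}(\Bbbk,\Bbbk)=R^\Gamma$ is finitely generated. It also follows that $(R\otimes M)^\Gamma$ is finite over $R^\Gamma$ for each finite-dimensional $\Bbbk\Gamma$-module $M$.

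We next show that $H$ is graded by parity (compare \cite{GG}). Lift the generators of $A$ equivariantly to skew-primitive elements of $H$. Each quadratic relation, evaluated on these lifts, is skew-primitive for an even permutation $g$, so it is a multiple of $1-g$. By a dimension count, these identities and the action of $\Gamma$ present $H$. Thus $H$ is a $\ZZ/2$-graded algebra, with the lifts odd and $\Gamma$ even.

The coradical filtration gives a multiplicative spectral sequence from $R^\Gamma$ to $\Ext^\bullet_H(\Bbbk,\Bbbk)$. Its differentials preserve the parity of the internal degree and raise the cohomological degree by one. They vanish by Proposition \ref{prop:parity}, so $\Ext^\bullet_H(\Bbbk,\Bbbk)$ is finitely generated.

Finally, give $M$ the filtration concentrated in degree zero. The resulting spectral sequence starts from $(R\otimes M)^\Gamma$, which is finite over the Noetherian ring $R^\Gamma$ of permanent cycles. Its abutment $\Ext^\bullet_H(\Bbbk,M)$ is therefore finitely generated.
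\end{proof}

\end{document}
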